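\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,booktabs,enumitem}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Oo}{\mathbb O}
\newcommand{\Kk}{\mathbb K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\mathsf h}
\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf k}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Coker}{Coker}
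\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}

\title[Curvature and diameter of homotopy spheres]{Hitchin's $\alpha$-invariant, positive sectional curvature and almost maximal diameter on homotopy spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A homotopy sphere of dimension $7$, $8$, $9$, $10$, $13$, $18$, $22$, $24$ or $30$ is shown to have vanishing $\alpha$-invariant exactly when it carries metrics of sectional curvature at least $1$ and diameter arbitrarily close to $\pi$. Thus the conclusion of the Grove--Shiohama diameter sphere theorem cannot be improved to diffeomorphism. We also obtain positive sectional curvature on the exotic $16$-sphere, on the Kervaire spheres of dimensions $17$ and $21$, and on every homotopy $(4k-1)$-sphere of order prime to $(2k+1)!$.
\end{abstract}

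\maketitle

\section{Introduction}

The Dirac operator of a smooth homotopy $n$-sphere $\Sigma$ has a real index
\[
 \alpha(\Sigma)\in KO_n(\mathrm{pt}).
\]
By the theorems of Hitchin \cite{Hitchin} and Stolz \cite{Stolz}, for $n\geq5$ this index is the only obstruction to positive scalar curvature on $\Sigma$. He, Liu and Yau \cite{HLY9}, and Chen, Deng, Ni and Zhang \cite{CDNZ}, showed that for $n=9$ it is also the only obstruction to positive sectional curvature.

We extend their theorem to five further dimensions and give it a sharp quantitative form. A closed manifold with $\sec\geq1$ has diameter at most $\pi$, and by Toponogov's theorem only the round sphere attains this value. Grove and Shiohama \cite{GS} proved that the manifold is homeomorphic to a sphere as soon as its diameter exceeds $\pi/2$. This left open whether it can be an exotic sphere, even when the diameter is close to $\pi$; see \cite{GW}. We show that it can.

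\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a smooth homotopy $n$-sphere, where
\[
 n\in\{7,8,9,10,13,16,18,22,24,30\}.
\]
Then the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
 \item $\Sigma$ has a metric with $\sec>0$;
 \item $\Sigma$ has a metric with $\sec\geq0$;
 \item $\Sigma$ has a metric of positive scalar curvature;
 \item $\alpha(\Sigma)=0$.
\end{enumerate}
If $n\neq16$, they are also equivalent to
\begin{enumerate}[label=\textup{(\roman*)},start=5]
 \item for every $\eps>0$, $\Sigma$ has a metric with $\sec\geq1$ and $\diam>\pi-\eps$.
\end{enumerate}
\end{theorem}

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres. Table~\ref{tab:groups} lists the groups concerned. A generator that does not bound a parallelizable manifold is named by its image in the cokernel of the $J$-homomorphism, in Toda's notation. In particular $\kappa$ denotes the element of the $14$-stem.

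\begin{table}[ht]
\centering\small
\begin{tabular}{@{}cccc@{}}
\toprule
$n$&$\Theta_n$&$\ker\alpha$&generators of $\ker\alpha$\\
\midrule
$7$&$\Z/28$&$\Z/28$&Gromoll--Meyer sphere\\
$8$&$\Z/2$&$\Z/2$&$\epsilon$\\
$9$&$(\Z/2)^3$&$(\Z/2)^2$&Kervaire sphere, $\eta\epsilon$\\
$10$&$\Z/6$&$\Z/3$&$\beta_1$\\
$13$&$\Z/3$&$\Z/3$&$\alpha_1\beta_1$\\
\midrule
$16$&$\Z/2$&$\Z/2$&$\eta^*$\\
$18$&$\Z/8\oplus\Z/2$&$\Z/8$&$\nu^*$\\
$22$&$(\Z/2)^2$&$(\Z/2)^2$&$\epsilon\kappa$, $\nu\bar\sigma$\\
$24$&$\Z/2$&$\Z/2$&$\eta\eta^*\sigma$\\
$30$&$\Z/3$&$\Z/3$&$\beta_1^3$\\
\bottomrule
\end{tabular}
\caption{The homotopy spheres of Theorem~\ref{thm:main}.}\label{tab:groups}
\end{table}

In other dimensions we prove the following.

\begin{theorem}\label{thm:second}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Condition \textup{(v)} holds for the Kervaire spheres of dimensions $17$ and $21$. It holds for some exotic sphere in each dimension $n\geq7$ with $n\equiv3\pmod4$ and $n\not\equiv255\pmod{256}$.
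\item Let $k\geq2$. Every element of $\Theta_{4k-1}$ whose order is prime to $(2k+1)!$ has a metric with $\sec>0$. In particular, positively curved exotic spheres exist in every dimension $4k-1\geq7$.
\end{enumerate}
\end{theorem}

We do not prove that (iv) implies (i) in all dimensions. The lowest cases left undecided are the odd multiples of the generator of $\Theta_{11}$ and the exotic $14$-sphere. We also do not know whether the exotic $16$-sphere satisfies (v).

\subsection{Related work}
The equivalence of (i)--(iv) is known for $n=7$ \cite{HLY7}, for $n=8,10$ \cite{GG1}, for $n=9$ \cite{HLY9,CDNZ} and for $n=13$ \cite{CDN}. Liu, Liu and Yau \cite{LLY} obtain strongly positive curvature in the same dimensions. What is new in Theorem~\ref{thm:main} is condition (v), together with the dimensions $16,18,22,24,30$. Galaz-Garc\'ia \cite{GG2}, extending \cite{DHZ}, found positively curved exotic spheres for $n\equiv3\pmod4$, $n\not\equiv255\pmod{256}$, and treated the excluded dimensions below $2^{16}$ by computer. Theorem~\ref{thm:second}(a) applies to his spheres, and part (b) removes the exception. In dimension $23$, part (b) gives $1414477$ oriented classes, against the $65506$ recorded in \cite{LLY}.

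The use of small fibers with a concave radius function, and of a long northern disc, comes from the two-disc method of \cite{HLY7,DHZ,GG1,HLY9}. The connection-metric estimate for general sphere fibers is in \cite{LLY}, and a positively curved cylinder between a metric and its pullback appears in \cite{CDNZ}. We add two geometric ingredients. We apply the method one dimension lower, where it produces a \emph{path} of positively curved metrics. We also extend it to the octonionic Hopf fibration, whose fibers are not the orbits of a group action. Spreading a path of metrics along a neck is familiar for scalar and Ricci curvature \cite{GL,Perelman}. The identification of plumbing boundaries by Toda brackets is due to Frank \cite{Frank}, and we prove the version we need.

\subsection{Outline of the proof}
Section~\ref{sec:conv} associates a homotopy sphere $\Sigma_\beta$ with a $j$-parameter family $\beta$ of gauge transformations. Sections~\ref{sec:coker} and~\ref{sec:bP} identify such spheres. In Section~\ref{sec:geom} we consider the subgroup $\cP_n\subset\Theta_n$ of attaching maps that preserve the path component of the round metric among positively curved metrics on $S^{n-1}$. Its elements satisfy (v). The groups $\cP_n$ are closed under multiplication by $\eta$, $\nu$ and $\sigma$, and they contain $\Sigma_\beta$ when $j\geq1$. For $j=0$ we obtain positive curvature only. Section~\ref{sec:end} combines these facts. The appendices treat connection metrics and the warping functions.

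\section{Homotopy spheres and clutching conventions}\label{sec:conv}

\subsection{Twisted spheres and suspension}
Let $n\geq7$. The assignment $\varphi\mapsto\Sigma_\varphi=D^n\cup_\varphi(-D^n)$ is an isomorphism $\pi_0\Diff^+(S^{n-1})\to\Theta_n$ \cite{KM,Cerf}. The framed bordism classes of the stable framings of $\Sigma$ form a coset $p(\Sigma)\in\Coker J_n$, and $p$ is a homomorphism with kernel $bP_{n+1}$. The groups and generators in Table~\ref{tab:groups} are taken from \cite{KM,Toda,Mimura,MMO}; see also \cite{IWX}. We only need subgroups generated by given classes, so signs will often be ignored.

Put $I=[0,1]$. For $j\geq1$, represent a class in $\pi_j\Diff^+(S^m)$ by a smooth family $\varphi_{u,s}$, $(u,s)\in I^{j-1}\times I$, that is the identity near $\partial I^j$. The maps $(s,x)\mapsto(s,\varphi_{u,s}(x))$ of an equatorial band $I\times S^m\subset S^{m+1}$ extend by the identity. This defines Gromoll's suspension
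\[
 \mathsf S:\pi_j\Diff^+(S^m)\longrightarrow\pi_{j-1}\Diff^+(S^{m+1}).
\]

Suppose $\varphi$ is supported in a polar cap $D^m\subset S^m$, and let $a\in\pi_kSO(m)$ with $k<m$. Let $[a,\varphi]$ denote the family $u\mapsto a(u)\varphi a(u)^{-1}\varphi^{-1}$. The sphere defined by $\mathsf S^k[a,\varphi]$ is the Milnor--Munkres--Novikov pairing of $a$ and $\Sigma_\varphi$. Bredon \cite{Bredon} proved that
\begin{equation}\label{eq:Bredon}
 p\bigl(\Sigma_{\mathsf S^k[a,\varphi]}\bigr)=\pm J(a)\,p(\Sigma_\varphi).
\end{equation}

\subsection{Gauge transformations}
Let $G=S^3$. For $\Kk=\Hh$ or $\Oo$, put $d=\dim\Kk$ and define the Hopf map
\[
 H:\Kk^2\to\R\oplus\Kk,\qquad H(x,y)=(|x|^2-|y|^2,\,2y\bar x).
\]
It makes $S^{2d-1}$ the unit sphere bundle of the rank-$d$ Hopf bundle over $S^d$. Except over one point, the fibers of this bundle are the lines $\{(x,ux):x\in\Kk\}$. We consider two kinds of Euclidean space $V$. Each comes with a Euclidean bundle $\xi\to B$, a connection $\nabla$ and a group $\cG(V)$.

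\begin{itemize}
\item[(Q)] $V$ is an orthogonal $G$-representation of dimension at least three, $B=S(V)$, and $\xi=B\times\Hh$ has the trivial connection. The action $q\star(y,v)=(qy,qv)$ is free on $S(\xi)$, and $(y,v)\mapsto v^{-1}y$ identifies the quotient with $S(V)$. The group $\cG(V)$ consists of the smooth sections of $SO(\xi)$ that commute with $\star$.
\item[(O)] $V=\Oo^2$, $B$ is the $8$-sphere of curvature $4$, and $\xi$ is the Hopf bundle with its standard connection. Here $S(\xi)=S(V)$, and $\cG(V)$ consists of all smooth sections of $SO(\xi)$.
\end{itemize}

In both cases $\cG(V)$ acts on $S(V)$. For $\beta\in\pi_j\cG(V)$ we put
\[
 \Sigma_\beta=\Sigma_{\mathsf S^j\beta}\in\Theta_{j+\dim V}.
\]
We let $q\in G$ act on $\Hh^2$ by right multiplication with $\bar q$. Then the orbits are the Hopf fibers, and $\cG(\Hh^2)$ is the full $SO(4)$-gauge group of the Hopf bundle.

In case (Q), let $\theta,b:S(V)\to G$ satisfy $\theta(qy)=q\theta(y)q^{-1}$ and $b(qy)=b(y)$. Then $v\mapsto\theta(y)vb(y)^{-1}$ lies in $\cG(V)$ and acts on $S(V)$ by $y\mapsto b(y)\theta(y)^{-1}y$.

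\begin{lemma}[Known models]\label{lem:known}
Each of the following spheres is $\Sigma_\beta$ for some $V$ of type \textup{(Q)} and some $\beta\in\pi_1\cG(V)$: a generator of $\Theta_7$; the exotic $8$-sphere; an exotic $n$-sphere, for each $n\geq11$ with $n\equiv3\pmod4$ and $n\not\equiv255\pmod{256}$.
\end{lemma}

\begin{proof}
Let $\theta:S(\R\oplus V)\to G$ be conjugation equivariant, with the same value at both poles. This value is central. Replacing $\theta$ by $-\theta$ changes the attaching map by a rotation, so we may take the value to be $1$. After precomposition with a map collapsing small polar caps, the restrictions of $\theta$ to the latitudes form a based loop in $\cG(V)$ that defines the same sphere.

The map $\theta(z,w)=we^{\pi z}w^{-1}$ on $S(\im\Hh\oplus\Hh)$, with $G$ acting by conjugation, gives a generator of $\Theta_7$ \cite{DMR}. It equals $1$ at $(0,\pm1)$. Speran\c ca's exotic $8$-sphere \cite{Speranca} is given by a map on $S(\R\oplus\Hh\oplus\im\Hh)$ that equals $1$ near the nonfree orbits \cite[Section 4.2]{HLY9}. The exotic spheres of \cite[Theorem A]{GG2} are given by maps on $S(\R^3\oplus\Hh^m)$. These are central, and hence constant, on the fixed $2$-sphere.
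\end{proof}

\section{Classes detected in the cokernel of $J$}\label{sec:coker}

Let $\ell=d+j$ with $j\geq0$, and put $n=d+\ell$. A neighborhood of a Hopf fiber in $S^{2d-1}$ is parametrized by $(x,u)\mapsto(x,ux)/\sqrt{1+|u|^2}$. Its product with $I^j$ is a tube $S^{d-1}\times D^\ell\subset S^{n-1}$. The framing of this tube differs from the standard one by
\[
 t:S^{d-1}\to SO(d)\subset SO(\ell),\qquad t(x)u=ux.
\]
The map $t$ generates $\pi_{d-1}SO$. Hence $\gamma=J(t)$ generates $\pi^s_{d-1}$, and it is $\nu$ or $\sigma$ up to a unit.

Regard $SO(d-1)$ as the stabilizer of $1\in S^{d-1}$. A class $g\in\pi_\ell SO(d-1)$ defines an element $\beta(g)\in\pi_j\cG(\Kk^2)$, which acts on the tube by $(x,u)\mapsto(g(u)x,u)$. Write $J'$ for the unstable $J$-homomorphism and $E$ for suspension.

\begin{proposition}\label{prop:bracket}
Let $g=a\circ b$, where $a\in\pi_iSO(d-1)$ and $b\in\pi_\ell(S^i)$. Suppose that $g$ vanishes in $\pi_\ell SO$ and that $\pi_{i+d}BO$ is torsion free. Then the coset $\pm p(\Sigma_{\beta(g)})$ meets the stable Toda bracket $\langle\gamma,J(a),b\rangle$.
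\end{proposition}

\begin{proof}
\emph{A filling.} Write $S^n=(S^{d-1}\times D^{\ell+1})\cup(D^d\times S^\ell)$ and reparametrize the first piece by $t$. The gluing map becomes $(x,y)\mapsto(x,t(x)y)$. Let $D^\ell\subset S^\ell$ be a cap about a pole fixed by $SO(\ell)$. Projection along the polar axis is an isotopy from $S^{d-1}\times D^\ell$ to our tube in the equator. Therefore $\Sigma=\Sigma_{\beta(g)}$ is obtained from the two pieces by the gluing map
\[
 (x,y)\longmapsto(x',t(x')y),\qquad x'=g(y)x.
\]
As in \cite{Milnor}, this is the boundary of the manifold $W$ formed from $D^d\times D^{\ell+1}$ by attaching a $d$-handle with framing $t^{-1}$ and an $(\ell+1)$-handle with framing $g$. Thus $W\simeq S^d\vee S^{\ell+1}$. Let $c:W\to S^d$ project the $d$-handle to its core and collapse the rest. Since $g$ is stably trivial, $TW$ is stably isomorphic to $c^*\zeta$ for a generator $\zeta\in\pi_dBO$.

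The map $c|_\Sigma$ is the Pontryagin--Thom map of $0\times S^\ell\subset D^d\times S^\ell$. This sphere is isotopic to $\{1\}\times S^\ell$, which bounds the disc $\{1\}\times D^{\ell+1}$ in the first piece. Its framing differs by $g$ from the one extending over that disc. Hence $c|_\Sigma$ represents $\pm EJ'(g)=\pm f\circ E^db$, where $f=EJ'(a)\in\pi_{i+d}(S^d)$.

\emph{The bordism class.} Closed $n$-manifolds with a map to $S^d$ and a stable isomorphism of the tangent bundle with the pullback of $\zeta$ have bordism group $\pi_n(C)$. Here $C=S^0\cup_{\pm\gamma}e^d$ is the Thom spectrum of $-\zeta$. The inclusion $\iota$ of the bottom cell corresponds to constant maps. The projection to the top cell corresponds to taking the framed preimage of a point.

The class $f$ has finite order, because it is suspended from an odd sphere. So $f^*\zeta$ is trivial, and a trivialization gives $z=[S^{i+d},f]\in\pi_{i+d}(C)$. The suspension $f$ maps a hemisphere into a hemisphere, over which $\zeta$ is trivial. The chosen structure therefore induces the standard framing of $TS^{i+d}$ near the preimage of an equatorial point. Consequently $z$ projects to $\pm J(a)$ on the top cell. With the pulled-back structure, $[S^n,f\circ E^db]=z\circ b$.

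Homotope $c|_\Sigma$ to be constant outside a disc. Then $(\Sigma,c)$ is the connected sum of a framed copy of $\Sigma$ and $\pm(S^n,f\circ E^db)$ with some structure. A change of structure on $S^n$ alters its class by an element of $\iota(\im J)$. Since $(\Sigma,c)$ bounds $W$, some $x\in p(\Sigma)$ satisfies $\iota(x)=\pm z\circ b$. By the definition of the bracket, $\pm x\in\langle\gamma,J(a),b\rangle$.
\end{proof}

We use two choices of $a$. The first is conjugation, $\Ad\in\pi_{d-1}SO(d-1)$, which is stably twice a generator. The second is a class $e\in\pi_8SO(7)$ with $J(e)=\eta\sigma$, which exists because $\pi_8(SO/SO(7))=0$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}ccccccc@{}}
\toprule
$n$&$\Kk$&$j$&$a$&$b$&bracket&$p(\Sigma_{\beta(g)})$\\
\midrule
$10$&$\Hh$&$2$&$\Ad$&$\alpha_1\in\pi_6(S^3)$&$\langle\alpha_1,\alpha_1,\alpha_1\rangle$&$\beta_1$\\
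$16$&$\Oo$&$0$&$\Ad$&$\eta\in\pi_8(S^7)$&$\langle\sigma,2\sigma,\eta\rangle$&$\eta^*$\\
$17$&$\Oo$&$1$&$\Ad$&$\eta^2\in\pi_9(S^7)$&$\langle\sigma,2\sigma,\eta^2\rangle$&$\eta\eta^*$\\
$18$&$\Oo$&$2$&$\Ad$&$\nu\in\pi_{10}(S^7)$&$\langle\sigma,2\sigma,\nu\rangle$&$\nu^*$\\
$19$&$\Oo$&$3$&$e$&$\nu\in\pi_{11}(S^8)$&$\langle\sigma,\eta\sigma,\nu\rangle$&$\bar\sigma$\\
$22$&$\Hh$&$14$&$\Ad$&$\bar\epsilon_3\in\pi_{18}(S^3)$&$\langle\nu,2\nu,\eta\kappa\rangle$&$\epsilon\kappa\bmod\nu\bar\sigma$\\
$30$&$\Hh$&$22$&$\Ad$&$\alpha_1\beta_1^2\in\pi_{26}(S^3)$&$\langle\alpha_1,\alpha_1,\alpha_1\beta_1^2\rangle$&$\beta_1^3$\\
\bottomrule
\end{tabular}
\caption{Twists along a Hopf fiber. Entries are given up to units, at the prime $3$ for $n=10,30$ and at the prime $2$ otherwise.}\label{tab:brackets}
\end{table}

\begin{corollary}\label{cor:table}
The spheres in Table~\ref{tab:brackets} have the stated images under $p$.
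\end{corollary}

\begin{proof}
In each row $g$ has finite order. The torsion of $\pi_*SO$ has exponent two and $\pi_{11}SO=\Z$, so $g$ is stably trivial. Also $\pi_7BO=\pi_{15}BO=0$ and $\pi_{16}BO=\Z$. Hence Proposition~\ref{prop:bracket} applies.

The remaining facts are in \cite{Toda}. Toda's generators satisfy
\begin{gather*}
 \beta_1\in\pm\langle\alpha_1,\alpha_1,\alpha_1\rangle,\qquad
 \epsilon\in\langle\eta,2\nu,\nu\rangle,\qquad
 \bar\sigma\in\langle\nu,\eta\sigma,\sigma\rangle,\\
 \eta^*\in\langle\sigma,2\sigma,\eta\rangle,\qquad
 \nu^*\in\langle\sigma,2\sigma,\nu\rangle.
\end{gather*}
The class $\beta_1$ desuspends to $S^5$, and $\bar\epsilon_3$ stabilizes to $\eta\kappa$. Stable brackets may be reversed up to sign, and $\langle x,y,z\rangle w\subset\langle x,y,zw\rangle$. So each bracket contains the listed element.

The indeterminacy is $\gamma\pi^s_{n-d+1}+\pi^s_{i+d}\,b$. It is generated by $\eta\rho\in\im J$ for $n=16$, by $\eta^2\rho\in\im J$ for $n=17$, and by $\nu\bar\sigma$ for $n=22$. It vanishes in the other rows. For $n=19$ this uses $\eta^*\nu\in\sigma\langle2\sigma,\eta,\nu\rangle\subset\sigma\pi^s_{12}=0$.
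\end{proof}

\section{Classes that bound parallelizable manifolds}\label{sec:bP}

\subsection{Kervaire spheres}
The sum of $d$ complex squares consists of two components of the Hopf map. This gives a pullback model in the spirit of \cite{Speranca}.

\begin{proposition}\label{prop:Kervaire}
For $(d,j)=(4,1)$, $(8,1)$ and $(8,5)$, the Kervaire sphere of dimension $2d+j$ is $\Sigma_\beta$ for some $\beta\in\pi_j\cG(\Kk^2)$.
\end{proposition}

\begin{proof}
Put $c=(j+3)/2$ and $f(z)=z_1^3+z_2^2+\dots+z_c^2$. Identify $w=x+\sqrt{-1}\,y\in\Cc^d$ with $(x,y)\in\Kk^2$. Then
\[
 H(w)=\Bigl(\sum w_i^2,\;2\im(y\bar x)\Bigr)\in\Cc\oplus\R^{d-1}.
\]
The Kervaire sphere is the link of $f(z)+\sum w_i^2=0$ \cite{Brieskorn}. Let $X=S(\Cc^c\oplus\R^{d-1})=S^{j+d+1}$, and define $\psi:X\to\R^{d+1}$ by $\psi(z,u)=(-f(z),u)$. The set
\[
 \Sigma=\{(\chi,w)\in X\times\Kk^2:\psi(\chi)=H(w)\}
\]
is a cross-section of the weighted scaling action on the punctured variety, so it is diffeomorphic to the link.

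Zero is a regular value of $\psi$, and $\psi^{-1}(0)$ is the link of $f$. It is a circle or a homotopy $5$-sphere, so it is diffeomorphic to $S^j$. It is unknotted because $\dim X\geq2j+2$. We may therefore write
\[
 X=(S^j\times D^{d+1})\cup(D^{j+1}\times S^d),
\]
with $\psi(s,v)$ a constant multiple of $A(s)v$ on the first piece, for some $A:S^j\to O(d+1)$. The map $A$ is null-homotopic. For $j=5$ this holds because $\pi_5SO(9)=0$. For $j=1$, the map $\psi/|\psi|$ on the second piece contracts $A$ among self-maps of $S^d$, and $J$ is injective on $\pi_1$. So we may assume $A=1$.

The part of $\Sigma$ over the first piece is now $S^j\times D^{2d}$. The part over the second is the sphere bundle of a Euclidean bundle, which is isomorphic to $D^{j+1}$ times the Hopf bundle. Thus
\[
 \Sigma=(S^j\times D^{2d})\cup_\beta(D^{j+1}\times S^{2d-1})
\]
for a based map $\beta:S^j\to\cG(\Kk^2)$, which we take to be supported in a cap $D^j$. Moving $D^j\times S^{2d-1}$ into the equator, as in Proposition~\ref{prop:bracket}, shows that $\Sigma=\Sigma_\beta$.
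\end{proof}

\subsection{Dimensions $4k-1$}
Let $k\geq3$ and $V=\im\Hh\oplus\Hh^{k-1}$, with $G$ acting by conjugation on $\im\Hh$ and by left multiplication on $\Hh^{k-1}$. The next computation is analogous to those of \cite{DHZ,GG2}. A different representation and an invariant transition make the answer much simpler.

\begin{proposition}\label{prop:bP}
There is $\beta\in\pi_0\cG(V)$ such that every element of $\Theta_{4k-1}$ of order prime to $(2k+1)!$ is a multiple of $\Sigma_\beta$.
\end{proposition}

\begin{proof}
\emph{The invariant.} Put $\mathsf R=\Z[1/(2k+1)!]$. The Hirzebruch polynomial $L_k$ has coefficients in $\mathsf R$. Its coefficient of $p_k$ is $s_k=2^{2k}(2^{2k-1}-1)|B_{2k}|/(2k)!$. If $\Sigma=\partial W$ with $W$ oriented, the classes $p_1,\dots,p_{k-1}$ lift uniquely to $H^*(W,\partial W)$. By the signature theorem,
\[
 \mu(\Sigma)=\sign W-L_k(p_1,\dots,p_{k-1},0)[W]\in\mathsf R/s_k\mathsf R
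\]
is independent of $W$ and additive in $\Sigma$. It equals the unit $8$ on the generator of $bP_{4k}$. The group $\pi^s_{4k-1}$ has no torsion at primes larger than $2k+1$. The formula for the order of $bP_{4k}$ \cite{KM} now shows that $\mu:\Theta_{4k-1}\otimes\mathsf R\to\mathsf R/s_k\mathsf R$ is an isomorphism. It suffices to find $\beta$ for which $\mu(\Sigma_\beta)$ is a unit.

\emph{The attaching map.} Write $y=(z,w)\in V$. Invariant maps $b:S(V)\to G$ that equal $1$ for $|z|\geq1/2$ correspond to based maps on the Thom space of the adjoint bundle over $\Hh P^{k-2}$. This space has cells of dimensions $3,7,\dots,4k-5$. The obstructions to extending a map from the bottom cell lie in the finite groups $\pi_{4i+2}(S^3)$, $i\leq k-2$. By Serre's theorem their orders are units of $\mathsf R$. Taking the pointwise $m$th power of a map multiplies its obstruction by $m$. Hence there is a smooth $b$ whose degree $N$ on the bottom cell is a unit of $\mathsf R$. Let $\beta$ be the corresponding gauge transformation, acting by $y\mapsto b(y)y$. Extend $b$ to $V\setminus0$ by $b(y)=b(y/|y|)$.

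\emph{A filling.} Let $Q=(D(\im\Hh)\times S(\Hh^{k-1}\oplus\Hh))/G$, with points $[y,v]=[z,w,v]$. The formula $\Phi[y,v]=[y,vb(y)^{-1}]$ defines a homeomorphism of $Q$. It is the identity near $\partial Q$ and is smooth except at the single point $y=0$. It preserves the disc $\Delta=\{|y|\leq1/2\}$, and it restricts to $\beta$ on $\partial\Delta\cong S(V)$.

Form the open book with page $Q$ and monodromy $\Phi$. It is the union of two copies of $Q\times I$ along their boundaries, so its signature is zero. Remove the interior of the mapping torus of $\Delta$. The result is a smooth manifold $W$ of signature zero, bounded by $(S^1\times S^{4k-2})\#(\pm\Sigma_\beta)$. Attaching a $2$-handle along the circle changes neither the signature nor the decomposable Pontryagin numbers. So $W$ computes $\pm\mu(\Sigma_\beta)$.

Let $F:G\times S^1\to S^4$ be the collapse of $G\vee S^1$. The mapping torus of $(g,v)\mapsto(g,vg^{-1})$ on $G\times\Hh$ is the pullback under $F$ of a Hopf bundle $\lambda$. Consequently $W$ is the free $G$-quotient of the set of all $(z,\omega,w,v)$ with
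\begin{gather*}
 (z,\omega)\in S(\im\Hh\oplus\Cc),\qquad v\in\lambda_{F(b(z,w),\arg\omega)},\\
 |w|^2+|v|^2=1,\qquad |(z,w)|\geq\tfrac12.
\end{gather*}
This is meaningful at $\omega=0$ because $b=1$ nearby. Let $\lambda'$ be the quaternionic line bundle associated with this principal $G$-bundle, and let $\mathcal E$ be the rank-four bundle in which $v$ lies. The adjoint bundle coming from $z$ cancels the tangent bundle along the orbits. Thus $TW$ is stably $(k-1)\lambda'\oplus\mathcal E$.

Define $x,u\in H^4(W)$ by $p(\lambda')=(1+x)^2$ and $p(F^*\lambda)=(1+u)^2$, where $p$ now denotes the total Pontryagin class. Then $u^2=0$. Writing formally $x=t^2$ and $u=s^2$, the bundle $\mathcal E$ has Pontryagin roots $t\pm s$ and Euler class $\pm(x-u)$. Its section $v$ vanishes transversely along the closed manifold
\[
 Y=\bigl(S(\im\Hh\oplus\Cc)\times S(\Hh^{k-1})\bigr)/G,
\]
which is an $S^4$-bundle over $\Hh P^{k-2}$. We have $x^{k-1}[Y]=0$ and $x^{k-2}u[Y]=\pm N$. Monomials of degree $k\geq3$ that are divisible by $u^2$ evaluate to zero on $W$. Modulo $u^2$,
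\[
 x^k=(x-u)(x^{k-1}+x^{k-2}u),\qquad x^{k-1}u=(x-u)x^{k-2}u.
\]
Hence $x^k[W]=x^{k-1}u[W]=\pm N$.

\emph{The characteristic number.} Put $C=\coth t$. Since $\coth(t+s)\coth(t-s)\equiv C^2+s^2(C^4-1)$ modulo $s^4$, the $L$-class is
\[
 (tC)^{2k-2}(t^2-s^2)\bigl(C^2+s^2(C^4-1)\bigr).
\]
Its part of degree $k$ is $c_0x^k+c_1x^{k-1}u$, where
\[
 c_0=[t^0]C^{2k},\qquad c_1=-[t^0]C^{2k}+[t^{-2}](C^{2k+2}-C^{2k-2}).
\]
The identity $(C^m)'=m(C^{m-1}-C^{m+1})$ shows first that all odd powers of $C$ have residue $1$. It then gives $[t^{-2}](C^{m+1}-C^{m-1})=1/m$ for odd $m$. The class $p_k$ is an integral polynomial in $x$ and $u$, so including it changes nothing modulo $s_k$. Therefore
\[
 \mu(\Sigma_\beta)=\pm N\Bigl(\frac1{2k+1}+\frac1{2k-1}\Bigr)=\pm\frac{4kN}{4k^2-1},
\]
which is a unit of $\mathsf R$.
\end{proof}

\section{Paths of positively curved metrics}\label{sec:geom}

Let $h$ denote a unit round metric. Let $\cR(S^m)$ be the space of metrics with $\sec>0$, with the $C^\infty$ topology, and let $\cR_0(S^m)$ be the path component of $h$. Define $K_0(S^m)\subset\pi_0\Diff^+(S^m)$ as the stabilizer of $\cR_0(S^m)$, and put
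\[
 \cP_n=\{\Sigma_\varphi:[\varphi]\in K_0(S^{n-1})\}.
\]
This is a subgroup of $\Theta_n$. For $j\geq1$, let $K_j(S^m)\subset\pi_j\Diff^+(S^m)$ consist of the families for which $u\mapsto\varphi_u^*h$ is null-homotopic in $\cR(S^m)$. In these definitions $h$ may be replaced by any metric in $\cR_0(S^m)$. Since positivity is an open condition, paths and homotopies may be taken smooth in their parameters.

Every positively curved rotationally symmetric metric $dt^2+F^2h$ lies in $\cR_0$. Indeed, after scaling the meridians to length $\pi$, the admissible functions $F$ form a convex set containing $\sin t$. We write $\cK(P,P')=\langle R(P,P')P',P\rangle$ for the curvature numerator.

\subsection{Necks and the diameter}

\begin{lemma}[A parabolic neck]\label{lem:neck}
Let $M$ be a closed manifold of dimension at least two. Let $g_s$ and $Z_s$, $s\in I$, be smooth families of positively curved metrics and of vector fields on $M$. They may depend smoothly on a further compact parameter. There are $\delta>0$ and $T\geq1$ such that all the metrics
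\[
 dt^2+t\,g_s(dx+Z_s\,ds,\,dx+Z_s\,ds),\qquad s=\delta\log(t/T),
\]
on $[T,Te^{1/\delta}]\times M$ have $\sec>0$.
\end{lemma}

\begin{proof}
Pulling back by the flow of $-Z_s$ reduces to the case $Z_s=0$, with another compact family $g_s$. Let $\sec_{g_s}\geq c>0$. The constants below are independent of $\delta\leq1$ and $T$. The level sets of $t$ have shape operator
\[
 S=\frac1{2t}\bigl(1+\delta\,g_s^{-1}\partial_sg_s\bigr).
\]
The radial curvature operator is $-S'-S^2=(1+O(\delta))/(4t^2)$. The covariant derivative of $S$ along a level set has norm $O(\delta t^{-3/2})$, and by Codazzi's equation it bounds the mixed terms. By Gauss's equation, tangential planes have curvature at least $c/t-O(t^{-2})$.

Every plane has an orthonormal basis $a\partial_t+bX,\ Y$, with $X,Y$ orthonormal and tangential. For small $\delta$ and large $T$ its curvature is at least
\[
 \frac{a^2}{5t^2}-\frac{C\delta|ab|}{t^{3/2}}+\frac{c\,b^2}{2t}.
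\]
If $C^2\delta^2<2c/5$, this is a positive definite form in $|a|/t$ and $|b|/\sqrt t$.
\end{proof}

\begin{proposition}[Almost maximal diameter]\label{prop:diam}
Every $\Sigma\in\cP_n$ satisfies condition \textup{(v)}.
\end{proposition}

\begin{proof}
Let $\Sigma=\Sigma_\varphi$. Choose a path $g_s$ from $h$ to $\varphi^*h$ in $\cR(S^{n-1})$ that is constant near its ends. Take a positively curved rotationally symmetric metric $dt^2+F^2h$ on $\R^n$ with $F=\sqrt t$ for $t\geq1$. Insert the neck of Lemma~\ref{lem:neck}, and continue beyond it by $dt^2+F^2\varphi^*h$. Fix $T_1>Te^{1/\delta}+1$. Let $R\geq2T_1$ be so large that $\sec\geq R^{-2}$ on $\{t\leq T_1\}$.

For $t\geq T_1-1$, redefine $F$ as the continuation that solves $F''=-kF$. Here $k$ is smooth, equals $1/(4t^2)$ near $T_1-1$, equals $R^{-2}$ for $t\geq T_1$, and lies between these two functions in between. Radial planes have curvature $k\geq R^{-2}$. As long as $F'\geq0$, the function $F'^2+F^2/R^2$ is nonincreasing, and it is initially at most $1$. So tangential planes also have curvature at least $R^{-2}$.

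Sturm comparison with $\sqrt t$ gives $F'/F\geq1/(2T_1)$ at $T_1$. Hence for $t\geq T_1$,
\[
 F=c\sin\Bigl(\theta+\frac{t-T_1}R\Bigr),\qquad 0<\theta\leq\tan\theta\leq\frac{2T_1}R.
\]
Cut off the disc where $F$ attains its maximum, at distance at least $\pi R/2-2T_1$ beyond $T_1$. Glue it by $\varphi$ to the rotationally symmetric disc with the same function $F$. The result is a smooth metric on $\Sigma_\varphi$ with $\sec\geq R^{-2}$, in which the two centers are at least $\pi R-4T_1$ apart. Divide lengths by $R$ and let $R\to\infty$.
\end{proof}

\begin{proposition}[Suspension]\label{prop:susp}
For $j\geq1$ and $m\geq2$, we have $\mathsf S\,K_j(S^m)\subset K_{j-1}(S^{m+1})$.
\end{proposition}

\begin{proof}
Let $\varphi_{u,s}$ represent a class in $K_j(S^m)$. Choose positively curved metrics $g_{u,s,\lambda}$, $\lambda\in I$, that equal $\varphi_{u,s}^*h$ for $\lambda=1$ and equal $h$ when $\lambda=0$ or $(u,s)$ is near $\partial I^j$. Put $Z_{u,s,\lambda}=\lambda(d\varphi_{u,s})^{-1}\partial_s\varphi_{u,s}$, and take $\delta$ and $T$ from Lemma~\ref{lem:neck}.

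Let $\bar g$ be a positively curved rotationally symmetric metric on $S^{m+1}$ that contains $dt^2+th$, $T\leq t\leq Te^{1/\delta}$, as a band. Replace this band by the neck for $(u,\lambda)$. The resulting metrics are positively curved. They equal $\bar g$ when $\lambda=0$ or $u$ is near $\partial I^{j-1}$. For $\lambda=1$ they are the pullbacks of $\bar g$ under $(t,x)\mapsto(t,\varphi_{u,s(t)}(x))$, and this family represents $\mathsf S\varphi$.
\end{proof}

\begin{corollary}[Products]\label{cor:products}
Let $\Sigma\in\cP_n$, and let $x\in\im J_k$ with $1\leq k\leq n-3$. Then some $\Sigma'\in\cP_{n+k}$ has $p(\Sigma')=x\,p(\Sigma)$.
\end{corollary}

\begin{proof}
Write $x=J(a)$ with $a\in\pi_kSO(n-1)$, and $\Sigma=\Sigma_\varphi$ with $\varphi$ supported in a polar cap. The family $[a,\varphi]$ pulls $h$ back to $(\varphi^{-1})^*(a(u)^{-1})^*\varphi^*h$. Deforming $\varphi^*h$ to $h$ makes this family constant. So $[a,\varphi]\in K_k(S^{n-1})$. Now apply Proposition~\ref{prop:susp} $k$ times and use \eqref{eq:Bredon}.
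\end{proof}

\subsection{Warped Cheeger deformations}
Let $dt^2+F^2h$ be a smooth rotationally symmetric metric on $S(\R\oplus V)$, and let $r=r(t)>0$ be a smooth function on this sphere. We define a metric $g(F,r)$ on $S(\R\oplus V)$. In case (Q) it is the $\star$-quotient of $dt^2+F^2h+r^2h_{S^3}$. For constant $r$ this is Cheeger's deformation \cite{Cheeger}. In case (O) we put
\begin{equation}\label{eq:oct}
 g(F,r)=dt^2+F^2h_{\mathrm H}+\varrho^2h_{\mathrm V},\qquad\varrho^{-2}=F^{-2}+r^{-2},
\end{equation}
where $h=h_{\mathrm H}+h_{\mathrm V}$ is the splitting given by the Hopf fibration. This metric is smooth at the poles. Indeed, it equals $dt^2+F^2h-F^4(F^2+r^2)^{-1}h_{\mathrm V}$, and in Cartesian coordinates $|w|^4h_{\mathrm V}=|w|^2|dw|^2-\frac14|dH|^2$ is polynomial. Formula \eqref{eq:oct} also describes the quotient metric for the Hopf action on $V=\Hh^3$.

In case (Q), let $L$ bound the norm of the infinitesimal action $K_y:\im\Hh\to T_yS(V)$. In case (O), put $L=1$, which is the value for $\Hh^3$.

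\begin{lemma}\label{lem:cheeger}
Suppose that $|r'|\leq1$ and that
\begin{equation}\label{eq:criterion}
 -\frac{F''}F-\frac{L^2F^2(r'')_+}{r^3}>0,\qquad
 \frac{1-F'^2}{F^2}-\frac{2L^2F(F'r')_+}{r^3}>0
\end{equation}
everywhere, including the limits at the poles. Then $g(F,r)$ has $\sec>0$.
\end{lemma}

\begin{proof}
\emph{Case \textup{(Q)}.} This is the estimate of \cite[Section 6.4]{HLY9}. The curvature operator of the doubly warped product is diagonal, with entries
\[
 -\frac{F''}F,\quad-\frac{r''}r,\quad\frac{1-F'^2}{F^2},\quad-\frac{F'r'}{Fr},\quad\frac{1-r'^2}{r^2}\geq0.
\]
Vectors orthogonal to the $\star$-orbits have the form $P=x\partial_t+X+TX$ and $P'=y\partial_t+Y+TY$. Here $T=-(F/r)K^*$ in orthonormal frames, so $\|T\|\leq LF/r$. Moreover $|X\otimes TY-Y\otimes TX|^2\leq2\|T\|^2|X\wedge Y|^2$. If $c_1,c_2$ denote the two expressions in \eqref{eq:criterion}, it follows that
\[
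 \cK(P,P')\geq c_1|xY-yX|^2+c_2|X\wedge Y|^2.
\]
This is positive for independent $P,P'$. At a pole, such vectors are tangent to the positively curved base. O'Neill's formula gives the claim.

\emph{Case \textup{(O)}.} We compare with $\Hh^3$. For both $V=\Oo^2$ and $V=\Hh^3$, the curvature of \eqref{eq:oct} is given by \eqref{eq:Berger} and \eqref{eq:cylinder} in Appendix~\ref{app:conn}, with $\tau=\varrho/F\leq1$. Apart from the term $3F^{-2}(1-\tau^2)|A_XY|^2$, these formulas involve only inner products and the operators $J_U,J_{U'}$.

Given a plane for $\Oo^2$, choose orthonormal vertical vectors $e_1,e_2$ whose span contains $U$ and $U'$. Then $J_{e_1},J_{e_2}$ are anticommuting orthogonal complex structures on the horizontal space $\R^8$. The same is true for an orthonormal vertical pair in $S(\Hh^3)$, whose horizontal space is also $\R^8$. Any two such pairs of complex structures are conjugate in $O(8)$. We can therefore transfer the plane isometrically to the quaternionic model, at the same $t$, preserving all the other terms.

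The base has curvature $4$ for $\Oo^2$ and at most $4$ for $\Hh^3$. So $|A_XY|=|X\wedge Y|$ in the first case and $|A_XY|\leq|X\wedge Y|$ in the second. Hence the curvature of the given plane is at least the minimal curvature of the quaternionic model, which is positive by case (Q). By continuity the same bound holds at the poles.
\end{proof}

\subsection{Changing the connection}

\begin{theorem}\label{thm:twist}
Let $V$ be of type \textup{(Q)} or \textup{(O)}, and let $\beta\in\pi_j\cG(V)$. If $j=0$, then $\Sigma_\beta$ has a metric with $\sec>0$. If $j\geq1$, then $\Sigma_\beta\in\cP_{j+\dim V}$.
\end{theorem}

For $j=0$ and type (Q), compare \cite{HLY9,LLY}.

\begin{proof}
\emph{The connections.} Let $\mathcal Z=[2\pi/3,3\pi/4]\times B$, with the positively curved metric $dt^2+\sin^2t\,g_B$. Pull $\xi$ and $\nabla$ back to $\mathcal Z$. If $j=0$, consider the connection $(1-\chi(t))\nabla+\chi(t)\beta^*\nabla$, where $\chi$ is $0$ near the left end and $1$ near the right end. If $j\geq1$, use $t$ as the last parameter of $\beta$. This gives gauge transformations $\beta_u$, $u\in I^{j-1}$, supported in the interior of $\mathcal Z$, and we consider
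\[
 \nabla_{u,\lambda}=(1-\lambda)\nabla+\lambda\beta_u^*\nabla,\qquad\lambda\in I.
\]
In either case we have a compact family of metric connections, which are $\star$-invariant in case (Q). Let $\Lambda$ be the constant of Lemma~\ref{lem:conn} for this family.

\emph{The background metric.} Choose $A$ so large that on $\mathcal Z$ both $-A\cos t$ and $-A\cos t-1/(2\sin^2t)$ have Hessian at most $-(\Lambda+1)$. This is possible because the Hessian of $-\cos t$ is at most $-1/2$ there. Take $F$ and $\psi$ from Lemma~\ref{lem:warp}, and put $r_s=\eps+\eps^3s\psi$ for $s\in I$.

For small $\eps$, every pair $(F,r_s)$ satisfies \eqref{eq:criterion}. So does $(F,r)$ for every constant $r$. Decreasing $s$ to $0$ and then $r^{-2}$ to $0$ joins $g=g(F,r_1)$ to $dt^2+F^2h$ through positively curved metrics. Thus $g\in\cR_0(S(\R\oplus V))$.

\emph{The twisted metrics.} Over $\mathcal Z$, the metric $g$ in case (Q) is the $\star$-quotient of the connection metric of $\nabla$ with fiber radius $\eps+\eps^3\psi$. In case (O) it is itself the connection metric of $\nabla$, with fiber radius
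\[
 \varrho=\eps+\eps^3\Bigl(\psi-\frac1{2\sin^2t}+O(\eps^2)\Bigr),
\]
where the error is measured in $C^2$. By Lemma~\ref{lem:conn} and O'Neill's formula, for small $\eps$ we may replace $\nabla$ by any connection in our family without losing positive curvature.

For $j=0$, the new metric agrees with $g$ near the left end of the band and with $\beta^*g$ near the right end. Reattaching the southern disc by $\beta$ gives a smooth positively curved metric on $\Sigma_\beta$.

For $j\geq1$, the new metrics agree with $g$ near both ends and extend to $S(\R\oplus V)$. They equal $g$ when $\lambda=0$ or $u\in\partial I^{j-1}$, and they equal $\beta_u^*g$ when $\lambda=1$. Hence $\mathsf S\beta\in K_{j-1}(S(\R\oplus V))$. Applying Proposition~\ref{prop:susp} $j-1$ times gives $\mathsf S^j\beta\in K_0$.
\end{proof}

\section{Completion of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
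Clearly (v) implies (i), and (i) implies (ii) and (iii). Hitchin's theorem gives (iii)$\Rightarrow$(iv). For (ii)$\Rightarrow$(iv) we argue as in \cite[Proposition 2.1]{HLY9}. If $\alpha\neq0$, there is a nonzero harmonic spinor. When $\sec\geq0$, the Lichnerowicz formula then forces the scalar curvature to vanish. The metric is therefore flat, which is impossible on a closed simply connected manifold.

For $n=16$, the exotic sphere is the one in Table~\ref{tab:brackets}, and Theorem~\ref{thm:twist} gives (iv)$\Rightarrow$(i). In the other dimensions, Proposition~\ref{prop:diam} shows that $\cP_n\subset\ker\alpha$ and reduces (iv)$\Rightarrow$(v) to the equality of these two groups. By Theorem~\ref{thm:twist}, $\cP_n$ contains the spheres of Lemma~\ref{lem:known}, those of Proposition~\ref{prop:Kervaire}, and those of Table~\ref{tab:brackets} with $j\geq1$. This settles $n=7,8,10,18,30$. Corollary~\ref{cor:products} gives further elements, whose images under $p$ are
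\[
 \eta\cdot\epsilon\quad(n=9),\qquad
 \alpha_1\cdot\beta_1\quad(n=13),\qquad
 \nu\cdot\bar\sigma\quad(n=22),\qquad
 \sigma\cdot\eta\eta^*\quad(n=24).
\]
Together with the Kervaire $9$-sphere and the $22$-sphere of Table~\ref{tab:brackets}, they generate the remaining kernels in Table~\ref{tab:groups}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
For (a), apply Theorem~\ref{thm:twist} and Proposition~\ref{prop:diam} to the spheres of Proposition~\ref{prop:Kervaire} and Lemma~\ref{lem:known}.

In (b), the case $k=2$ is part of Theorem~\ref{thm:main}. For $k\geq3$, take $\beta$ from Proposition~\ref{prop:bP}. Every multiple $m\Sigma_\beta=\Sigma_{\beta^m}$ is positively curved by Theorem~\ref{thm:twist}. By Bang's theorem, $2^{2k-1}-1$ has a prime factor congruent to $1$ modulo $2k-1$. Being odd, this prime is at least $4k-1>2k+1$. It divides the order of $bP_{4k}$, so one of these spheres is exotic.
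\end{proof}

\appendix

\section{Curvature of connection metrics}\label{app:conn}

\subsection{The curvature formula}
Let $\xi$ be a Euclidean bundle of rank at least three, with a metric connection, over a Riemannian manifold $B$. For a function $r>0$ on $B$, the connection metric on $S(\xi)$ has round fibers of radius $r$, orthogonal to horizontal spaces that are isometric to $TB$. We identify its vertical vectors isometrically with those for $r=1$ by scaling. Let $A$ be O'Neill's tensor for $r=1$, and put $J_UX=A_XU$ and $\vartheta=d\log r$.

For horizontal $X,Y$ and vertical $U,U'$, set
\[
 M=X\otimes U'-Y\otimes U,\qquad\sh=|X\wedge Y|,\quad\sm=|M|,\quad\sk=|U\wedge U'|.
\]
The submersion equations \cite[9.28]{Besse} give
\begin{equation}\label{eq:conn}
\begin{split}
 \cK(X+U,Y+U')={}&\cK_B(X,Y)-3r^2|A_XY|^2+(r^{-2}-|\vartheta|^2)\sk^2\\
 &-r^{-1}\langle(\Hess r\otimes1)M,M\rangle\\
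 &+r^2\bigl(|J_{U'}X+J_UY|^2-4\langle J_UX,J_{U'}Y\rangle\bigr)\\
 &+T_0(X\wedge Y,U\wedge U')+rT_1(X\wedge Y,M)\\
 &+rT_2(\vartheta,X\wedge Y,M)+rT_3(\vartheta,M,U\wedge U').
\end{split}
\end{equation}
The tensors $T_i$ are independent of $r$. The tensor $T_1$ is linear in the covariant derivative of the curvature of $\xi$, and the others are linear in that curvature. All terms are written out in \cite[Appendix A]{HLY9} for $S^3$-bundles, and the curvature blocks for a general fiber are \cite[(2.3)--(2.8)]{LLY}. The following lemma is a form of \cite[Corollary 2.3]{LLY}.

\begin{lemma}\label{lem:conn}
Let $B$ be compact, possibly with boundary, with $\sec_B\geq c>0$. Fix a compact smooth family of metric connections on $\xi$. There is $\Lambda>0$ with the following property. If $\psi$ ranges over a $C^1$-bounded set of functions with $\Hess\psi\leq-\Lambda$, then for all sufficiently small $\eps$ all the connection metrics with $r=\eps+\eps^3\psi$ have $\sec>0$.
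\end{lemma}

\begin{proof}
Choose an orthonormal basis of the plane that diagonalizes the squared norm of the horizontal projection. Then $X\perp Y$ and $U\perp U'$, so $|\langle J_UX,J_{U'}Y\rangle|$ is bounded by a constant times $\sh\sk$. For small $\eps$ we have $|\vartheta|\leq1$, and \eqref{eq:conn} gives
\[
 \cK\geq\frac c2\sh^2+\frac\Lambda2\eps^2\sm^2+\frac{\sk^2}{2\eps^2}-C(\sh\sk+\eps\sh\sm+\eps\sm\sk).
\]
Here $C$ depends only on $B$ and the connections. In the variables $(x_1,x_2,x_3)=(\sh,\eps\sm,\sk/\eps)$, this form converges as $\eps\to0$ to $\frac12(cx_1^2+\Lambda x_2^2+x_3^2)-Cx_1x_2$. The limit is positive definite if $\Lambda>C^2/c$.
\end{proof}

\subsection{Hopf fibrations}
Consider $S^{15}\to S^8$ or $S^{11}\to\Hh P^2$. The total space for $r=1$ is the unit sphere, so $|J_UX|=|U||X|$. Since $J_U$ is skew, it follows that $J_UJ_{U'}+J_{U'}J_U=-2\langle U,U'\rangle$. Put
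\[
 \omega=\langle J_UX,J_{U'}Y\rangle-\langle J_{U'}X,J_UY\rangle.
\]
The third line of \eqref{eq:conn} then equals $r^2(\sm^2-3\omega)$. For $r=1$ the whole expression must equal $\sh^2+\sm^2+\sk^2$. Comparing terms of equal degree in $(U,U')$ gives $\cK_B=\sh^2+3|A_XY|^2$, $T_1=0$ and $T_0=3\omega$. Hence the numerator for $h_{\mathrm H}+\tau^2h_{\mathrm V}$ is
\begin{equation}\label{eq:Berger}
 \cK_\tau=\sh^2+\tau^2\sm^2+\tau^{-2}\sk^2+3(1-\tau^2)\bigl(|A_XY|^2+\omega\bigr).
\end{equation}

Now take the metric $dt^2+F^2h_{\mathrm H}+\varrho^2h_{\mathrm V}$, and put $\tau=\varrho/F$, $a=F'/F$ and $b=\varrho'/\varrho$. A level set has shape operator $a+(b-a)\Pi$, where $\Pi$ is the vertical projection. In orthonormal frames its O'Neill tensor is $(\tau/F)A$. Its fibers are totally geodesic, so
\[
 (\nabla_{X+U}\Pi)(Y+U')=\frac\tau F(A_XU'-A_XY).
\]
Every plane is spanned by vectors $x\partial_t+X+U$ and $Y+U'$. The Gauss, Codazzi and Riccati equations give its numerator:
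\begin{equation}\label{eq:cylinder}
\begin{split}
 \cK={}&F^{-2}\cK_\tau-(a^2\sh^2+ab\,\sm^2+b^2\sk^2)
 -x^2\Bigl(\frac{F''}F|Y|^2+\frac{\varrho''}\varrho|U'|^2\Bigr)\\
 &+6x(a-b)\frac\tau F\langle J_{U'}X,Y\rangle.
\end{split}
\end{equation}

\section{The warping functions}\label{app:warp}

\begin{lemma}\label{lem:warp}
Given $A,L>0$, there are a smooth rotationally symmetric metric $dt^2+F^2h$, $t_-\leq t\leq\pi$, on a sphere and a smooth function $\psi(t)$ on it with the following properties. For $t\geq2\pi/3$ we have $F=\sin t$ and $\psi=-A\cos t$. Everywhere, including the poles,
\[
 -\frac{F''}F>L^2F^2(\psi'')_+,\qquad\frac{1-F'^2}{F^2}>2L^2F(F'\psi')_+.
\]
\end{lemma}

\begin{proof}
For small $\delta>0$, start with the paraboloid used in \cite[Section 3.1]{LLY}, given by $F(t_-)=0$ and $F'=\delta/\sqrt{\delta^2+F^2}$. It has
\[
 -\frac{F''}F=\frac{\delta^2}{(\delta^2+F^2)^2},\qquad
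 \frac{1-F'^2}{F^2}=\frac1{\delta^2+F^2},\qquad FF'\leq\delta.
\]
Choose $t_-$ so that the graph of $F$ meets that of $\sin t$ at $t=7\pi/12$, and continue by $\sin t$. The slope drops at this corner, so we can round it within $(\pi/2,2\pi/3)$ keeping $F''<0$. Then everywhere $F\leq1$, $FF'\leq2\delta$ and $(1-F'^2)/F^2\geq1/2$.

Let $\psi'$ vanish from $t_-$ until $F=\delta$. Let it increase to $A$ while $F$ increases from $\delta$ to $2\delta$. This interval has length at least $\delta$, so we may arrange $\psi''\leq2A/\delta$. Afterwards let $\psi'$ be nonincreasing, and equal to $A\sin t$ for $t\geq2\pi/3$. Choose the constant of integration so that $\psi=-A\cos t$ there.

The second inequality holds once $4L^2A\delta<1/2$. Where $\psi''>0$ we have $-F''/F\geq1/(25\delta^2)$ and $L^2F^2\psi''\leq8L^2A\delta$. So the first inequality also holds for small $\delta$.
\end{proof}

\end{document}
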